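\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{xcolor}
\usepackage[framemethod=tikz]{mdframed}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\MDC}{\textsc{Min Degree Cut}}
\newcommand{\STC}{\textsc{Min Max $s$-$t$ Cut}}
\newcommand{\MMD}{\textsc{Min Max Disagreements}}
\newcommand{\DEF}{\textsc{Min Defect 2-Coloring}}

\title{Nearly Logarithmic Hardness for Min-Max Cuts\\ and Local Correlation Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
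We study cut problems in which the cost of a cut is its \emph{degree}, the largest number of cut edges at a single vertex. Cuts of degree one are the classical matching cuts. Recognizing graphs that have one is NP-complete, which rules out approximation ratios below $2$. We show that the hardness is nearly logarithmic, already in simple unweighted $n$-vertex graphs. We prove two main results.
\begin{itemize}
\item \textbf{The threshold for global cuts.} Unless NP has quasi-polynomial time algorithms, the minimum degree of a cut cannot be approximated within $(\log n)^{1-\eps}$ for any $\eps>0$. Under the Exponential Time Hypothesis (ETH), the hardness is $\Omega(\log n/(\log\log n)^4)$. The exponent of $\log n$ is optimal, since a short argument gives ratio $O(\log n)$.
\item \textbf{Terminals, clustering and coloring.} The same $(\log n)^{1-\eps}$ hardness holds for the min-max versions of $s$-$t$ cut, multiway cut, multicut and correlation clustering on general graphs, and for minimizing the defect of a $2$-coloring. For these problems, ETH gives $\Omega(\log n/(\log\log n)^2)$.
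\end{itemize}
The natural long code reduction does not get past $\sqrt{\log n}$. We replace the long code with a gadget built from linear sketches. A cut edge of the gadget carries one long label, and everything else about its position can be compressed repeatedly while the edge stays cut.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Most graph partitioning problems ask us to cut few edges in total. A partition with a small total can still be very bad for an individual vertex, which may lose nearly all of its edges. When vertices represent users or machines, it is natural to ask instead that \emph{every} vertex lose few edges. This objective has been studied independently in structural graph theory, in clustering, and in graph coloring. This paper is about how well it can be approximated.

\subsection{Cuts of Small Degree}

We start with the version that has no terminals.

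\begin{definition}[Degree of a Cut]
A cut of a graph $G=(V,E)$ is a partition of $V$ into two nonempty sides. Its \emph{degree} is the maximum, over all vertices $v$, of the number of neighbors of $v$ on the other side. In \MDC, the goal is to find a cut of least degree.
\end{definition}

Cuts of degree at most $1$ are called \emph{matching cuts}. They go back to Graham \cite{Graham70}, and Chv\'atal settled their complexity.

\begin{theorem}[\cite{Chvatal84}]\label{thm:chvatal}
It is NP-complete to decide whether a graph has a matching cut.
\end{theorem}

Gomes and Sau \cite{GS21} introduced the name \emph{$d$-cut} for a cut of degree at most $d$, and extended this theorem to every fixed $d$. For approximation, Theorem~\ref{thm:chvatal} excludes ratios below $2$. We are not aware of a published bound that grows with the size of the graph. We prove one that is nearly logarithmic.

\begin{theorem}[First Main Result]\label{thm:global}
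The following hold for \MDC{} on simple unweighted $n$-vertex graphs.
\begin{enumerate}
\item For every $\eps>0$, there is no polynomial-time $(\log n)^{1-\eps}$-approximation, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{\polylog n})$.
\item Assuming ETH, there is a constant $c>0$ for which there is no polynomial-time approximation with ratio $c\log n/(\log\log n)^4$.
\end{enumerate}
\end{theorem}

Only the power of $\log\log n$ can be improved here, because of the following upper bound. It is a fractional form of the familiar halving argument for subgraphs of the hypercube. We include its short proof to show that Theorem~\ref{thm:global} is nearly tight; the contribution of this paper lies in the lower bounds.

\begin{proposition}\label{prop:upper}
\MDC{} has a polynomial-time $O(\log n)$-approximation.
\end{proposition}

\subsection{Terminals, Correlation Clustering, and Defective Coloring}

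In correlation clustering \cite{BBC04}, every edge of the input graph is positive or negative. A positive edge \emph{disagrees} with a partition of the vertices if it joins two different parts, and a negative edge disagrees if it lies inside a part. Puleo and Milenkovic \cite{PM16} proposed to count disagreements separately at each vertex. Charikar, Gupta, and Schwartz \cite{CGS17} studied this objective on general graphs, together with the cut problems that it captures.

\begin{definition}[Min-Max Clustering and Cuts \cite{PM16,CGS17}]
In \MMD, the goal is a partition that minimizes the largest number of disagreeing edges at a vertex. In \textsc{Min Max Multicut}, the goal is to disconnect some given pairs of vertices, while minimizing the largest number of deleted edges at a vertex. \textsc{Min Max Multiway Cut} is the case of all pairs from a terminal set, and \STC{} is the case of one pair.
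\end{definition}

Complete graphs admit constant ratios \cite{PM16,CGS17,KMZ19}. The guarantee for general graphs is much weaker.

\begin{theorem}[\cite{CGS17}]
\MMD{} has a polynomial-time $O(\sqrt n)$-approximation on general graphs, even with edge weights.
\end{theorem}

Recent work still quotes this as the best known ratio \cite{RSDON26}. On the other side, the published hardness results that we know of do not exclude a constant.

A closely related problem comes from graph coloring. The \emph{defect} of a coloring is the largest number of neighbors that share a vertex's color, and \DEF{} asks for a $2$-coloring of least defect. Cowen, Goddard, and Jesurum \cite{CGJ97} showed that it is NP-complete to decide whether defect $1$ is possible. Kolman, Lidick\'y, and Sereni \cite{KLS10} gave an $O(\sqrt n)$-approximation, under the name \emph{fair odd cycle transversal}.

\begin{theorem}[Second Main Result]\label{thm:terminal}
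The following hold for each of \STC, \textsc{Min Max Multiway Cut}, \textsc{Min Max Multicut}, \MMD, and \DEF, on simple unweighted $n$-vertex graphs.
\begin{enumerate}
\item For every $\eps>0$, there is no polynomial-time $(\log n)^{1-\eps}$-approximation, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{\polylog n})$.
\item Assuming ETH, there is a constant $c>0$ for which there is no polynomial-time approximation with ratio $c\log n/(\log\log n)^2$.
\end{enumerate}
\end{theorem}

Table~\ref{tbl:results} collects these bounds. We do not prove a matching upper bound for the problems in Theorem~\ref{thm:terminal}, and we leave open whether they have $O(\log n)$-approximations. We also leave open whether our lower bounds follow from $\mathrm{P}\ne\mathrm{NP}$ alone.

\begin{table}[t]
\centering
\small
\begin{tabular}{llll}
\toprule
\textbf{Problem} & \textbf{Earlier hardness} & \textbf{This paper (ETH)} & \textbf{Upper bound}\\
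\midrule
\MDC & $2-\eps$ \cite{Chvatal84} & $\Omega(\log n/(\log\log n)^4)$ & $O(\log n)$\\
\STC & $2-\eps$, via \cite{Chvatal84} & $\Omega(\log n/(\log\log n)^2)$ & $O(\sqrt n)$ \cite{CGS17}\\
\MMD & $2-\eps$, via \cite{Chvatal84} & $\Omega(\log n/(\log\log n)^2)$ & $O(\sqrt n)$ \cite{CGS17}\\
\DEF & $2-\eps$ \cite{CGJ97} & $\Omega(\log n/(\log\log n)^2)$ & $O(\sqrt n)$ \cite{KLS10}\\
\bottomrule
\end{tabular}
\caption{Approximability on general graphs. The upper bound in the first row is Proposition~\ref{prop:upper}.}
\label{tbl:results}
\end{table}

\paragraph{Related Work on Sensitivity and Probabilistic Proofs.}
Several steps of our proof have well-known ancestors. Reducing from a repeated two-prover game and decoding to lists of answers is the framework of Lund and Yannakakis \cite{LY94}. The warmup below follows the pattern used for promise constraint satisfaction by Austrin, Guruswami, and H\aa stad \cite{AGH17}. Sliding a bichromatic edge along directions to which neither endpoint is sensitive is an idea of Simon \cite{Simon83}. Deleting insensitive pieces of an input until few are left appears in Nisan's bound on certificate complexity \cite{Nisan91}, and a similar local rule shows that a function of low sensitivity is determined by a small Hamming ball \cite{GNSTW16}. Replacing two evaluations of a polynomial by one evaluation on the line through them is a standard device in interactive proofs \cite{LFKN92}. The aim of shrinking the long code is shared with the short code of Barak et al.~\cite{BGHMRS15}, although the constructions are different.

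\section{Technical Overview}

This section is informal, and the proofs do not depend on it. To obtain a gap of $g$ with $g$ close to $\log n$, we need a reduction of size roughly $2^{\widetilde O(g)}$.

\subsection{The Long Code and the Square-Root Barrier}

A cut of small degree cannot split a large clique. Using cliques as variables, we can therefore impose any number of constraints on a labeling $\phi:X\to\{0,1\}$, each saying that few of the points $y_1,\dots,y_m$ are labeled differently from a point $x$. We call such a constraint a \emph{star}. A $g$-approximate solution may exceed the allowance of each star by a factor of $g$.

\paragraph{Warmup: Block Sensitivity.}
The long code \cite{BGS98} over $L$ labels has one point for each subset of $[L]$. An honest solution picks a label $a$ and sets $\phi(x)=1$ exactly when $a\in x$. For disjoint blocks $B_1,\dots,B_m$, at most one of the symmetric differences $x\oplus B_i$ is then labeled differently from $x$. If we impose all these stars, a $g$-approximate solution has block sensitivity at most $g$. By \cite{Nisan91} it has certificates of size at most $g^2$, and these serve as lists of candidate labels. Such lists carry information only when $L>g^2$, so the reduction has size at least $2^{g^2}$.

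\paragraph{Why Short Lists Are Expensive.}
Keeping only some of the points and stars does not seem to help. Consider an OR of polynomially many terms on disjoint variables, each with $g/2$ randomly signed literals. This function singles out no short list of labels. Yet it violates a given star only if more than $g$ different terms are satisfied by the points of that star, and this has probability $2^{-\Omega(g^2)}$. So the function passes any fixed collection of $2^{o(g^2)}$ stars.

We respond by giving up on short lists. Our lists have size $g^{O(g)}$, and to compensate we repeat the underlying game $\Theta(g\log g)$ times. A label now takes $\widetilde\Theta(g)$ bits, so the description of a point can mention only a constant number of labels.

\subsection{Sketch-Based Gadgets}

Our points are \emph{events}, that is, sets of assignments. The terminals are the empty event and the certain event. We maintain a \emph{cut pair}, consisting of an event $y$ and a partial assignment $C$ with $\phi(y)\ne\phi(y\oplus C)$. To read another variable, split $C$ into $C^0$ and $C^1$. One of the two steps from $y$ to $y\oplus C^0$ to $y\oplus C$ changes $\phi$, and it gives the next cut pair.

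For a fixed $y$ and a fixed set of variables, one star ensures that at most $g$ assignments $C$ form a cut pair with $y$. This would bound the lists if there were few possible events $y$. However, $y$ accumulates the discarded pieces $C^0$, and so it records the very label that we are reading.

\paragraph{Step (I): Compressing the Position.}
We force $y$ to stay a \emph{sketch}, meaning an event of the form ``$\ell\in A$'', where $\ell$ is a linear form over a field $\F$ of size $\poly(g)$ and $|A|\le 2g$. The rule that lets us move $y$ is the following. If we offer many changes to $y$, and no assignment is affected by more than a small fraction of them, then some change preserves both $\phi(y)$ and $\phi(y\oplus C)$.

We apply this rule three times. First, we enlarge $C^0$ to a hyperplane, which we can choose in many ways. The position now depends on two linear forms, so it is described by a subset of $\F^2$. Second, we delete points from this subset until at most $2g$ remain. Third, we enlarge these points to parallel lines, in one of many directions. The result is a sketch again.

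\paragraph{Step (II): Randomizing the Form.}
The set $A$ has only $O(g\log g)$ bits, but the form $\ell$ is as long as a label. The same moves let us mix $\ell$ with a uniformly random form. It follows that a label that occurs in one cut pair occurs together with half of \emph{all} forms. Double counting then bounds the number of such labels by $g^{O(g)}$.

\subsection{Removing the Terminals}

For \MDC{} we must exclude every nonconstant labeling, including those that agree on the two terminals. For this we encode the assignment as a low-degree polynomial, and allow forms to query that polynomial anywhere. Two queries can be merged into one on the line through them, by the same compression step as before. Thus every point of the construction has the label of an event that depends on a single query. A nonconstant labeling then has a cut pair on at most one query, and we can begin reading from there.

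\section{Preliminaries}

Logarithms are base $2$, and $\oplus$ denotes symmetric difference. The only consequence of ETH \cite{IP01} that we use is that 3-SAT on $n_0$ variables cannot be solved in time $2^{o(n_0)}$.

\paragraph{The Repeated Game.}
Let $\psi$ be a CNF formula in which each clause has three distinct variables. In the \emph{$k$-fold game} on $\psi$, a referee draws a tuple $u$ of $k$ independent uniformly random clauses. The referee then forms a tuple $v$ by drawing one variable uniformly and independently from each of them. One prover sees only $u$ and answers with a satisfying assignment to each of its clauses. The other sees only $v$ and answers with a value for each of its entries. They win if their answers agree in all $k$ positions. The \emph{value} of the game is the largest possible winning probability; private randomness does not increase it.

\begin{theorem}[PCP Theorem \cite{AS98,ALMSS98} and Parallel Repetition \cite{Raz98}]\label{thm:raz}
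There are a constant $\gamma\in(0,1]$ and a polynomial-time map from 3-CNF formulas $\psi_0$ to formulas $\psi$ as above, with the following properties. If $\psi_0$ is satisfiable, then so is $\psi$. Otherwise, for every $k\ge1$, the $k$-fold game on $\psi$ has value at most $2^{-\gamma k}$.
\end{theorem}

\paragraph{Star Systems.}
All of our reductions pass through one intermediate problem.

\begin{definition}[Star Systems]
A \emph{star system} consists of a finite set $X$ of points and a collection of stars. A \emph{star} has a center in $X$, a sequence of leaves in $X$ (repetitions are allowed), and an integer \emph{tolerance} $r\ge0$. Under a labeling $\phi:X\to\{0,1\}$, a leaf is \emph{cut} if its label differs from that of the center. The labeling is \emph{$g$-feasible} if every star of tolerance $r$ has at most $gr$ cut leaves. The \emph{size} of the system is the total number of points, stars and leaves.
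\end{definition}

The following routine translation into graphs is proved in Appendix~\ref{sec:missing}.

\begin{lemma}[From Stars to Graphs]\label{lem:graphs}
Let $g,R$ be positive integers. Consider a star system of size $\Sigma$ with tolerances in $\{0,1,R\}$ and with two distinct marked points $s,t$. For each problem in Theorem~\ref{thm:terminal}, one can build a simple unweighted instance in time $\poly(\Sigma,g,R)$ such that:
\begin{itemize}
\item If some $1$-feasible labeling has $\phi(s)\ne\phi(t)$, then the optimum is at most $R$.
\item If the optimum is at most $gR$, then some $g$-feasible labeling has $\phi(s)\ne\phi(t)$.
\end{itemize}
The same holds for \MDC, with ``has $\phi(s)\ne\phi(t)$'' replaced by ``is nonconstant'' in both places.
\end{lemma}

\paragraph{Roadmap.}
Section~\ref{sec:terminal} describes the gadget and proves Theorem~\ref{thm:terminal}. Section~\ref{sec:global} applies the gadget to a Reed--Muller code and proves Theorem~\ref{thm:global}. Section~\ref{sec:upper} proves Proposition~\ref{prop:upper}.

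\section{Hardness of Separating Two Terminals}\label{sec:terminal}

\subsection{Proof Setup}

Fix a formula $\psi$ on $N$ variables from Theorem~\ref{thm:raz}, and a target gap $g$ that exceeds a sufficiently large absolute constant. Set
$$k=\left\lceil \frac{10\,g\log g}{\gamma}\right\rceil,\qquad w=3k+1,\qquad R=2g^2,$$
and let $\F$ be a field of prime order $q\in[8g^3,16g^3]$. We will use the inequalities
\begin{equation}\label{eq:params}
g\le w\le R,\qquad 2gR\le q/2,\qquad 2g(q+1)^{2g}<g^{10g}\le 2^{\gamma k}.
\end{equation}

The construction takes two more ingredients. The first is an integer $d$ with $2\le d\le g$. The second is a linear code $\Omega\subseteq\F^M$, given by a basis. The variables of $\psi$ are identified with $N$ distinct coordinates of the code, and every $0/1$ assignment to them must extend to a codeword. For Theorem~\ref{thm:terminal} we will simply take $\Omega=\F^N$ and $d=2$. We allow other codes so that Section~\ref{sec:global} can reuse the analysis.

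\paragraph{Events.}
An \emph{event} is a subset of $\Omega$, and $[P]$ denotes the set of codewords $\omega$ that satisfy a condition $P$. A linear functional on $\Omega$ is \emph{supported on} a set $I$ of coordinates if it is a linear combination of the functionals $\omega\mapsto\omega_i$ with $i\in I$.

\begin{definition}[Sketches and Cylinders]
A \emph{form} is a linear functional supported on some set of at most $w+1$ coordinates.
\begin{itemize}
\item A \emph{sketch} is an event $[\ell\in A]$, where $\ell$ is a form, $A\subseteq\F$, and $|A|\le2g$. It is supported on $I$ if $\ell$ is.
\item A \emph{cylinder on $J$} is an event $C_{J,a}=[\omega|_J=a]$, where $|J|\le w$ and $a\in\F^J$.
\item An \emph{offset} is an event $C\oplus C'$, where each of $C,C'$ is a cylinder or is empty.
\end{itemize}
\end{definition}

For a tuple $z=(z_1,\dots,z_j)$ of field elements or of functionals, and for $\tau\in\F$, write
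$$z^{(\tau)}=z_1+\tau z_2+\dots+\tau^{j-1}z_j.$$
Two distinct vectors $z,z'\in\F^j$ have $z^{(\tau)}=z'^{(\tau)}$ for fewer than $j$ values of $\tau$. For $Y\subseteq\F^j$, let $Y^{(\tau)}=\{z^{(\tau)}:z\in Y\}$.

The next definition describes the intermediate events that we pass through on the way from one sketch to another. Fix a total order on $\F^d$.

\begin{definition}[Windows and Patterns]
A \emph{window} is a tuple $\lambda=(\lambda_1,\dots,\lambda_d)$ of linear functionals on $\Omega$ such that $\lambda^{(\tau)}$ is a form for every $\tau\in\F$. A \emph{tail} is a possibly empty final segment of an affine hyperplane of $\F^d$, in the fixed order. A \emph{pattern} is a set of the shape
$$Z=Y\oplus T_1\oplus\dots\oplus T_{2g+1},$$
where $Y\subseteq\F^d$ has at most $2g+1$ elements and each $T_i$ is a tail.
\end{definition}

We record two facts that will be used without comment. If $\ell,\ell'$ are supported on a common set of at most $w+1$ coordinates, then $(\ell,\ell',0,\dots,0)$ is a window. Also, let $\lambda$ be a window and let $\ell=\mu\circ\lambda$ for a nonzero linear map $\mu:\F^d\to\F$. Then a sketch $[\ell\in A]$ equals $[\lambda\in\mu^{-1}(A)]$, and $\mu^{-1}(A)$ is a pattern, being a disjoint union of at most $2g$ hyperplanes.

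\paragraph{The Construction.}
The point set $X$ consists of all events
$$[\lambda\in Z]\oplus E,$$
where $\lambda$ is a window, $Z$ is a pattern, and $E$ is an offset. Two descriptions of the same subset of $\Omega$ give the same point. The marked points are $s=\emptyset$ and $t=\Omega$; the latter is the cylinder on $J=\emptyset$. We include the following stars, for all choices of their parameters.

\begin{mdframed}[backgroundcolor=gray!15]
\begin{enumerate}
\item \textbf{Deletion stars} (tolerance $1$). Take a window $\lambda$, an offset $E$, and a pattern $Z=Y\oplus T_1\oplus\dots\oplus T_{2g+1}$ with $|Y|=2g+1$. The center is $[\lambda\in Z]\oplus E$. There is a leaf $[\lambda\in Z\oplus\{z\}]\oplus E$ for each $z\in Y$.

\item \textbf{Projection stars} (tolerance $R$). Take a window $\lambda$, an offset $E$, and $Y\subseteq\F^d$ with $|Y|\le2g$. The center is $[\lambda\in Y]\oplus E$. There is a leaf $[\lambda^{(\tau)}\in Y^{(\tau)}]\oplus E$ for each $\tau\in\F$.

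\item \textbf{Fingerprint stars} (tolerance $R$). Take a set $I$ of at most $w+1$ coordinates, a sketch $y$ supported on $I$, a cylinder $C_{J,a}$ with $J\subseteq I$, and an event $E$ that is a cylinder or is empty. The center is $y\oplus C_{J,a}\oplus E$. There is a leaf $y\oplus H_\tau\oplus E$ for each $\tau\in\F$, where $H_\tau=[(\omega|_J)^{(\tau)}=a^{(\tau)}]$.

\item \textbf{Label stars} (tolerance $1$). Take a sketch $y$ and a set $J$ of at most $w$ coordinates. The center is $y$. There is a leaf $y\oplus C_{J,a}$ for each $a\in\F^J$.

\item \textbf{Variable stars} (tolerance $0$). Take a sketch $y$, a cylinder $C$ on $J$, and a variable $i$ with $|J\cup\{i\}|\le w$. Let $C^b=C\cap[\omega_i=b]$. The center is $y\oplus C$, and the only leaf is $y\oplus C^0\oplus C^1$.

\item \textbf{Clause stars} (tolerance $0$). Take a sketch $y$ and a cylinder $C_{J,a}$ such that $a$ gives the three variables of some clause the $0/1$ values that falsify it. The center is $y$, and the only leaf is $y\oplus C_{J,a}$.
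\end{enumerate}
\end{mdframed}

All centers and leaves belong to $X$. In particular, if $y=[\ell\in A]$ in a fingerprint star, then $y\oplus H_\tau$ is described by the window $(\ell,(\omega|_J)^{(\tau)},0,\dots,0)$ and the symmetric difference of at most $2g+1$ hyperplanes.

\begin{lemma}[Size]\label{lem:size}
The star system has size $(Mq)^{O(wd)}$, and it can be built in time $(Mq)^{O(wd)}$.
\end{lemma}
\begin{proof}
There are $(Mq)^{O(w)}$ forms, cylinders, and sets $I$. A window is determined, by interpolation, by the $d$ forms $\lambda^{(0)},\dots,\lambda^{(d-1)}$. We can therefore list the windows by trying all $d$-tuples of forms and checking each remaining $\lambda^{(\tau)}$ against the list of forms. There are $q^{O(gd)}$ ways to write down a pattern, and each star has at most $q^w$ leaves. Since $g\le w$, the size bound follows.

It remains to recognize when two descriptions give the same event. Together they depend on only $O(wd)$ coordinates. We compute the projection of $\Omega$ to these coordinates by Gaussian elimination, and compare the descriptions on its $q^{O(wd)}$ elements.
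\end{proof}

\begin{lemma}[Completeness]\label{lem:complete}
If $\psi$ is satisfiable, then some $1$-feasible labeling has $\phi(s)\ne\phi(t)$.
\end{lemma}
\begin{proof}
Extend a satisfying assignment to a codeword $\omega^*$, and let $\phi(x)=1$ exactly when $\omega^*\in x$. Then $\phi(s)=0$ and $\phi(t)=1$. A leaf is cut exactly when $\omega^*$ lies in its symmetric difference with the center.

In a deletion star or a label star, these differences are pairwise disjoint. In a projection star, no leaf is cut if $\lambda(\omega^*)\in Y$. Otherwise, leaf $\tau$ is cut only if $\lambda(\omega^*)^{(\tau)}=z^{(\tau)}$ for some $z\in Y$, and this holds for at most $2gd\le R$ values of $\tau$. In a fingerprint star, no leaf is cut if $\omega^*|_J=a$, and otherwise fewer than $w\le R$ leaves are cut. Variable stars and clause stars have no cut leaf, because $\omega^*$ gives the variables $0/1$ values that satisfy $\psi$.
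\end{proof}

We now turn to soundness. In the next two subsections, $\phi$ is an arbitrary $g$-feasible labeling.

\subsection{Compression Lemma}

The main lemma replaces an event $[\lambda\in Z]$ by a sketch, while preserving two labels at once.

\begin{lemma}[Compression Lemma]\label{lem:compress}
Let $\lambda$ be a window, $Z$ a pattern, and $E_1,E_2$ offsets. For at least $q/2$ values $\tau\in\F$, there is a set $A\subseteq\F$ with $|A|\le2g$ such that
$$\phi\big([\lambda^{(\tau)}\in A]\oplus E_j\big)=\phi\big([\lambda\in Z]\oplus E_j\big)\qquad\text{for } j=1,2.$$
\end{lemma}
\begin{proof}
Write $Z=Y\oplus T_1\oplus\dots\oplus T_{2g+1}$. We modify this expression by the following two rules, which keep $|Y|\le2g+1$ and preserve both labels $\phi([\lambda\in Z]\oplus E_j)$.
\begin{itemize}
\item Suppose $|Y|=2g+1$. The deletion stars of this expression with offsets $E_1$ and $E_2$ each have at most $g$ cut leaves. Hence some $z\in Y$ gives a leaf that is cut in neither star. Remove $z$ from $Y$.
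\item Suppose $|Y|\le2g$ and some $T_i$ is nonempty. Remove the first element $z$ from $T_i$, and replace $Y$ by $Y\oplus\{z\}$. The set $Z$ does not change, and $T_i$ is still a tail.
\end{itemize}
The second rule shortens a tail, and the first rule is never applied twice in a row. So the process ends, and at that time $Z=Y$ and $|Y|\le2g$.

Now consider the projection stars of $(\lambda,Y)$ with offsets $E_1$ and $E_2$. Each has at most $gR$ cut leaves. By \eqref{eq:params}, at least $q/2$ values of $\tau$ give a leaf that is cut in neither. For these values we take $A=Y^{(\tau)}$.
\end{proof}

As a first application, a sketch can absorb a cylinder.

\begin{lemma}[Absorption Lemma]\label{lem:absorb}
Let $|I|\le w+1$, let $y$ be a sketch supported on $I$, and let $C$ be a cylinder on a set $J\subseteq I$. Let each of $E_1,E_2$ be a cylinder or be empty. Then there is a sketch $y'$ supported on $I$ such that
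$$\phi(y'\oplus E_j)=\phi(y\oplus C\oplus E_j)\qquad\text{for } j=1,2.$$
\end{lemma}
\begin{proof}
Write $y=[\ell\in A]$. The two fingerprint stars centered at $y\oplus C\oplus E_j$ have at most $2gR<q$ cut leaves in total. So some $\tau$ satisfies $\phi(y\oplus H_\tau\oplus E_j)=\phi(y\oplus C\oplus E_j)$ for both $j$. We have $y\oplus H_\tau=[\lambda\in Z]$ for the window $\lambda=(\ell,(\omega|_J)^{(\tau)},0,\dots,0)$ and some pattern $Z$. Apply Lemma~\ref{lem:compress}. The resulting sketch is supported on $I$, because every entry of $\lambda$ is.
\end{proof}

\subsection{Cut Pairs and Counting Lemma}

\begin{definition}[Cut Pairs]
Let $|J|\le w$. A \emph{cut pair on $J$} consists of a sketch $y$ supported on $J$ and an assignment $a\in\F^J$ such that $\phi(y)\ne\phi(y\oplus C_{J,a})$. The \emph{list} $L(J)$ is the set of all $a\in\F^J$ that occur in a cut pair on $J$.
\end{definition}

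We will show that listed assignments can always be extended, and that the lists are nevertheless small.

\begin{lemma}[Extension Lemma]\label{lem:extend}
Let $a\in L(J)$, and let $i$ be a variable with $|J\cup\{i\}|\le w$. Then $a$ has an extension $a'\in L(J\cup\{i\})$ with $a'_i\in\{0,1\}$.
\end{lemma}
\begin{proof}
Let $(y,a)$ be a cut pair, let $C=C_{J,a}$, and let $C^b=C\cap[\omega_i=b]$. Whenever $C^b$ is nonempty, it is the cylinder on $J\cup\{i\}$ of an assignment that extends $a$ and gives $i$ the value $b$. This is true also when $i\in J$. So it suffices to find $b\in\{0,1\}$ and a sketch $y'$ supported on $J\cup\{i\}$ with $\phi(y')\ne\phi(y'\oplus C^b)$, as this inequality forces $C^b\ne\emptyset$.

The variable star gives $\phi(y\oplus C^0\oplus C^1)=\phi(y\oplus C)\ne\phi(y)$. If $\phi(y)\ne\phi(y\oplus C^0)$, take $y'=y$ and $b=0$. Otherwise,
$$\phi(y\oplus C^0)\ne\phi(y\oplus C^0\oplus C^1),$$
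and we take $b=1$. If $C^0$ is empty, then $y'=y$ works. If not, we obtain $y'$ by applying Lemma~\ref{lem:absorb} to $y$ and $C^0$, with $I=J\cup\{i\}$, $E_1=\emptyset$, and $E_2=C^1$.
\end{proof}

\begin{lemma}[Counting Lemma]\label{lem:count}
For every set $J$ of at most $w$ coordinates, $|L(J)|\le 2g(q+1)^{2g}$.
\end{lemma}
\begin{proof}
For $c\in\F^J$, let $\ell_c(\omega)=\sum_{j\in J}c_j\omega_j$. Say that $c$ \emph{sees} an assignment $a$ if $([\ell_c\in A],a)$ is a cut pair for some $A$ with $|A|\le2g$. There are at most $(q+1)^{2g}$ choices of $A$. For each of them, the label star centered at $[\ell_c\in A]$ has at most $g$ cut leaves. Hence each $c$ sees at most $g(q+1)^{2g}$ assignments.

It now suffices to show that each $a\in L(J)$ is seen by at least half of all $c\in\F^J$. Choose a cut pair $([\ell_{c_0}\in A_0],a)$. For any $c$, the sketch $[\ell_{c_0}\in A_0]$ is described by a pattern in the window
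$$\lambda=(\ell_c,\ell_{c_0},0,\dots,0),\qquad\text{for which}\qquad\lambda^{(\tau)}=\ell_{c+\tau c_0}.$$
Apply Lemma~\ref{lem:compress} with the offsets $\emptyset$ and $C_{J,a}$. It shows that $c+\tau c_0$ sees $a$ for at least half of all $\tau\in\F$. When $c$ and $\tau$ are independent and uniform, $c+\tau c_0$ is uniform in $\F^J$, and the claim follows.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
If $L(J_0)\ne\emptyset$ for some set $J_0$ of at most one coordinate, then the $k$-fold game on $\psi$ has value greater than $2^{-\gamma k}$.
\end{lemma}
\begin{proof}
For a tuple $v$ of variables, let $J_v$ consist of $J_0$ and the variables in $v$. For a tuple $u$ of clauses, let $J_u$ consist of $J_0$ and the variables of those clauses. These sets have size at most $3k+1=w$.

By repeated use of Lemma~\ref{lem:extend}, for each $v$ we can fix some $b_v\in L(J_v)$ that gives $0/1$ values to the variables in $v$. The prover who receives $v$ answers according to $b_v$. The prover who receives $u$ draws a uniformly random element of $L(J_u)$. If it gives $0/1$ values that satisfy all clauses of $u$, this prover answers accordingly, and otherwise answers arbitrarily.

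Consider any pair $(u,v)$ that the referee can ask, so that $J_v\subseteq J_u$. Starting from $b_v$, apply Lemma~\ref{lem:extend} to each variable of $u$. This gives an extension $a\in L(J_u)$ of $b_v$ with $0/1$ values on all variables of $u$. It falsifies no clause of $u$, since otherwise its cut pair would violate a clause star. The provers win whenever this $a$ is drawn. By Lemma~\ref{lem:count} and \eqref{eq:params}, this has probability $1/|L(J_u)|>2^{-\gamma k}$.
\end{proof}

\subsection{Proof Wrapup}

\begin{proof}[Proof of Theorem~\ref{thm:terminal}]
Let $\psi_0$ be a 3-CNF formula on $n_0$ variables, and let $\psi$ be its image under Theorem~\ref{thm:raz}, so that $N\le\poly(n_0)$. Build the star system with $\Omega=\F^N$ and $d=2$, and apply Lemma~\ref{lem:graphs}.

If $\psi_0$ is satisfiable, then the optimum is at most $R$, by Lemma~\ref{lem:complete}. Conversely, suppose that the optimum is at most $gR$. Then some $g$-feasible labeling has $\phi(\emptyset)\ne\phi(\Omega)$. The empty event is a sketch with the zero form, and together with the empty assignment it is a cut pair on $J_0=\emptyset$. By Lemma~\ref{lem:sound} and Theorem~\ref{thm:raz}, $\psi_0$ is satisfiable. Thus a $g$-approximation on this instance decides $\psi_0$.

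By Lemma~\ref{lem:size}, both the running time of the reduction and the number $n$ of vertices are at most $2^S$, where
$$S=O\big(g\log g\cdot\log(n_0g)\big).$$

For the first part, take $g=\lceil(\log n_0)^b\rceil$ for a constant $b\ge5/\eps$, where we may assume $\eps<1$. For large $n_0$ we have $S\le(\log n_0)^{b+5}$. So the reduction takes quasi-polynomial time, and $(\log n)^{1-\eps}\le S^{1-\eps}\le g$.

For the second part, take $g=\lceil\sqrt{n_0}\rceil$. Then $S=O(g\log^2g)=o(n_0)$, so a polynomial-time $g$-approximation would contradict ETH. The function $x/\log^2x$ is increasing for large $x$, and so $\log n/(\log\log n)^2=O(S/\log^2S)=O(g)$. Hence $c\log n/(\log\log n)^2\le g$ for a small enough constant $c>0$.
\end{proof}

\section{Hardness without Terminals}\label{sec:global}

\paragraph{The Construction.}
Let $m=\lceil\log N\rceil$ and $d=m+2$, and assume $g\ge d$. Let $\Omega$ be the Reed--Muller code consisting of the evaluation tables $\omega:\F^m\to\F$ of all polynomials of total degree at most $m$. It has $M=q^m$ coordinates. Identify the variables of $\psi$ with distinct points of $\{0,1\}^m$. Every assignment to them extends to a multilinear polynomial, and hence to a codeword. We use the star system of Section~\ref{sec:terminal} for this code, with no additional stars.

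\paragraph{The Analysis.}
Fix a $g$-feasible labeling $\phi$. The new feature of this code is that we can shrink the support of a sketch. In this section we need to preserve only one label at a time, so we use Lemmas~\ref{lem:compress} and~\ref{lem:absorb} with $E_1=E_2$.

\begin{lemma}[Shrinking Lemma]\label{lem:shrink}
For every sketch $y$ and offset $E$, there is a sketch $y'$ supported on one coordinate such that $\phi(y'\oplus E)=\phi(y\oplus E)$.
\end{lemma}
\begin{proof}
Let $y=[\ell\in A]$ be supported on $j$ coordinates, where $2\le j\le w+1$. By induction, it suffices to find a suitable $y'$ supported on at most $j-1$ coordinates. Write
$$\ell(\omega)=\ell_0(\omega)+c_1\omega(p_1)+c_2\omega(p_2),$$
where $\ell_0$ is supported on the other $j-2$ coordinates. Let $p(\tau)=p_1+\tau(p_2-p_1)$. The restriction of a codeword to this line has degree at most $m<q$. So there are linear functionals $\beta_0,\dots,\beta_m$ on $\Omega$ with
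$$\omega(p(\tau))=\sum_{i=0}^m\beta_i(\omega)\,\tau^i\qquad\text{for all }\tau\in\F.$$
Let $\lambda=(\ell_0,\beta_0,\dots,\beta_m)$. Then
$$\lambda^{(\tau)}(\omega)=\ell_0(\omega)+\tau\cdot\omega(p(\tau)),$$
which is supported on at most $j-1$ coordinates. In particular, $\lambda$ is a window. Moreover, $\ell=\ell_0+c_1\beta_0+c_2(\beta_0+\dots+\beta_m)$, so $y=[\lambda\in Z]$ for a pattern $Z$. Lemma~\ref{lem:compress} now gives the required sketch.
\end{proof}

\begin{lemma}[Finding a First Cut Pair]\label{lem:first}
If $\phi$ is nonconstant, then $L(J_0)\ne\emptyset$ for some set $J_0$ of at most one coordinate.
\end{lemma}
\begin{proof}
Choose a point $x=[\lambda\in Z]\oplus C\oplus C'$ with $\phi(x)\ne\phi(\emptyset)$. We simplify it in three steps, none of which changes its label.
\begin{itemize}
\item Apply Lemmas~\ref{lem:compress} and~\ref{lem:shrink} with offset $C\oplus C'$. This gives $y_1\oplus C\oplus C'$, where $y_1$ is a sketch supported on one coordinate.
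\item If $C$ is nonempty, absorb it by Lemma~\ref{lem:absorb} with $E_1=E_2=C'$. This is allowed because $y_1$ and $C$ together involve at most $w+1$ coordinates. Then apply Lemma~\ref{lem:shrink} with offset $C'$. This gives $y_2\oplus C'$, where $y_2$ is supported on one coordinate.
\item Treat $C'$ in the same way, with the empty offset. This gives a sketch $y_3$ supported on one coordinate $p$.
\end{itemize}
We have $\phi(y_3)\ne\phi(\emptyset)$, so $y_3$ is nonempty. If its form is zero, then $y_3=\Omega$, and there is a cut pair on $J_0=\emptyset$. Otherwise $y_3=[\omega(p)\in A]$ for some $A$ with $|A|\le2g$. Starting from the empty set, add the elements of $A$ one at a time. Some addition changes the label, and it gives a cut pair on $J_0=\{p\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Start from a 3-CNF formula $\psi_0$ on $n_0$ variables, build the star system above, and apply Lemma~\ref{lem:graphs} for \MDC. If $\psi_0$ is satisfiable, then Lemma~\ref{lem:complete} gives a cut of degree at most $R$. If there is a cut of degree at most $gR$, then there is a nonconstant $g$-feasible labeling. In that case Lemmas~\ref{lem:first} and~\ref{lem:sound} and Theorem~\ref{thm:raz} show that $\psi_0$ is satisfiable.

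By Lemma~\ref{lem:size}, the running time and the number $n$ of vertices are at most $2^S$, where now
$$S=O(wd\cdot m\log q)=O\big(g\log^2g\cdot\log^2n_0\big).$$
We make the same two choices of $g$ as in the proof of Theorem~\ref{thm:terminal}; both satisfy $g\ge d$ for large $n_0$. For $g=\lceil(\log n_0)^b\rceil$ we again have $S\le(\log n_0)^{b+5}$, which proves the first part. For $g=\lceil\sqrt{n_0}\rceil$ we have $S=O(g\log^4g)=o(n_0)$. Hence $\log n/(\log\log n)^4=O(g)$, which proves the second part.
\end{proof}

\section{A Logarithmic Upper Bound for Global Cuts}\label{sec:upper}

We now prove Proposition~\ref{prop:upper}. For a function $f:V\to\mathbb{R}$, define
$$\|f\|=\max_{v\in V}\sum_{u:\,uv\in E}|f(u)-f(v)|.$$
This is a seminorm, and the degree of a cut is the seminorm of the indicator function of either side. We run the following algorithm for each $D\in\{0,\dots,n-1\}$ and keep the best cut found. The test in its loop is a linear program.

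\begin{mdframed}[backgroundcolor=gray!15]
\begin{center}\textbf{Algorithm $\mathsf{MergeOrCut}$}\end{center}
Input: A graph $G$ and a degree bound $D$.
\begin{itemize}
\item Start with the partition of $V$ into singletons. A \emph{witness} for two parts $P,Q$ is a function $f:V\to[0,1]$ with $\|f\|\le D$ that is constant on every part, equals $0$ on $P$, and equals $1$ on $Q$.
\item While some two parts have no witness, merge them.
\item If at least two parts remain, return the best cut of the form $(P,V\setminus P)$, where $P$ is a part.
\end{itemize}
\end{mdframed}

\begin{lemma}
If $G$ has a cut of degree at most $D$, then Algorithm $\mathsf{MergeOrCut}$ returns a cut of degree at most $45D\ln n$.
\end{lemma}
\begin{proof}
Fix a cut of degree at most $D$. As long as every part lies within one of its sides, the indicator of a side is a witness for any two parts on opposite sides. Such parts are therefore never merged, and at least two parts remain at the end.

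For a function $h$ that is constant on each final part, let
$$\Phi(h)=\sum_P e^{\min h-h(P)},$$
where the sum is over the final parts. Then $1\le\Phi(h)\le n$. Start with $h=0$, and suppose that there are distinct parts $P,Q$ with $h(P)=\min h$ and $h(Q)\le\min h+1/10$. Take a witness $f$ for them, and let $h_0=h+f$ and $h_1=h+1-f$. Both functions have minimum at most $\min h+1/10$. Convexity gives $e^{-f}+e^{-(1-f)}\le1+1/e$, and so
$$\Phi(h_0)+\Phi(h_1)\le e^{1/10}(1+1/e)\,\Phi(h)<\tfrac85\,\Phi(h).$$
We can therefore replace $h$ by one of $h_0,h_1$ so that $\Phi$ is multiplied by at most $4/5$, while $\|h\|$ grows by at most $D$.

This can be repeated at most $\log_{5/4}n\le4.5\ln n$ times. When it stops, some part $P$ satisfies $h(Q)>h(P)+1/10$ for every other part $Q$. Thus $h$ changes by more than $1/10$ along each edge leaving $P$, and the cut $(P,V\setminus P)$ has degree at most $10\|h\|\le45D\ln n$.
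\end{proof}

\appendix

\section{Missing Proofs}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lem:graphs}]
Let $B=(gR+1)(\Sigma+2)$, and create a clique $K_x$ on $B$ vertices for each point $x\in X$. For each star with center $x$ and tolerance $r$, choose a previously unused vertex of $K_x$ as its \emph{hub}. For each occurrence of a leaf $y\ne x$, join the hub to previously unused vertices of $K_y$, which we call \emph{ports}. The number of ports is $R/r$ if $r>0$, and $gR+1$ if $r=0$. At least $2(gR+1)$ vertices of each clique remain unused.

\smallskip\noindent\textbf{Cuts.}
Given a $1$-feasible labeling, put $K_x$ on side $\phi(x)$. Each hub has at most $R$ neighbors on the other side, each port has at most one, and the other vertices have none.

Conversely, a cut of degree at most $gR$ cannot split a clique, since a vertex in the smaller piece would have at least $B/2>gR$ neighbors on the other side. So the cut defines a nonconstant labeling. The degree bound at each hub shows that this labeling is $g$-feasible.

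This proves the claim for \MDC. For \STC, choose one terminal in $K_s$ and one in $K_t$. A set of edges that disconnects the terminals contains a cut that separates them, so the same argument applies. Multiway cut and multicut contain this problem as a special case.

\smallskip\noindent\textbf{Correlation Clustering.}
Declare all edges so far to be positive. Join one unused vertex of $K_s$ to $gR+1$ unused vertices of $K_t$ by negative edges. A $1$-feasible labeling with $\phi(s)\ne\phi(t)$ gives a partition into two parts of cost at most $R$.

Conversely, a partition of cost at most $gR$ splits no clique, by the same count applied to a smallest piece. The negative edges force it to separate $K_s$ from $K_t$. Set $\phi(x)=0$ exactly when $K_x$ lies in the same part as $K_s$. All edges from a hub to the ports of a cut leaf disagree with the partition, so $\phi$ is $g$-feasible.

\smallskip\noindent\textbf{Defective Coloring.}
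Replace each $K_x$ by a complete bipartite graph with sides $U_x,W_x$ of size $B$. Choose the hubs in $U_x$ and the ports in $W_x$. Also join one unused vertex of $U_s$ to $gR+1$ unused vertices of $U_t$. If $U_x$ has color $\phi(x)$ and $W_x$ has color $1-\phi(x)$ for every $x$, then an edge from a hub to a port is monochromatic exactly when its leaf is cut. So a $1$-feasible labeling with $\phi(s)\ne\phi(t)$ gives defect at most $R$.

Conversely, consider a coloring of defect at most $gR$. Some color occurs more than $gR$ times in $U_x$, so all of $W_x$ has the other color. This in turn forces all of $U_x$ to have the first color. Hence the coloring arises from a labeling $\phi$ as above. The hubs show that $\phi$ is $g$-feasible, and the edges between $U_s$ and $U_t$ show that $\phi(s)\ne\phi(t)$.
\end{proof}

\end{document}
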